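# A short proof of the Deser–Schwimmer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alexakis proved that a curvature scalar with conformally invariant integral is the sum of a local conformal invariant, a divergence and a multiple of the Pfaffian. We give a proof in a few pages. By varying the dimension, we first add a divergence that makes the conformal linearization of the integrand self-adjoint. The problem then becomes one in the cohomology of $\mathfrak{so}(n+1,1)$, which we solve using infinitesimal characters.

## 1. Introduction

A *natural tensor* is a linear combination of partial contractions of products of the metric and the covariant derivatives $\nabla^jR$ of its curvature. We give $\nabla^jR$ *weight* $j+2$; Alexakis uses the opposite sign. A *divergence* means $\nabla_aT^a$ for a natural vector field $T$.

**Theorem 1 (Alexakis).** *Let $P$ be a natural scalar of weight $n$ such that $\int_MP(g)\,dV_g$ is conformally invariant for every closed Riemannian $n$-manifold $(M,g)$. Then, in dimension $n$,*
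$$P=W+\nabla_aT^a+c\operatorname{Pf}.$$
*Here $W$ is a natural scalar with $W(e^{2\phi}g)=e^{-n\phi}W(g)$, $T$ is a natural vector field of weight $n-1$, $c$ is a constant, and $\operatorname{Pf}$ is the Pfaffian of the curvature.*

Natural scalars of odd weight vanish, and those of weight $2$ are multiples of the scalar curvature. We therefore assume $n=2l\ge4$.

**Previous work.** Deser and Schwimmer [DS] conjectured the theorem. Gilkey [G1] had treated integrals independent of the metric, and Branson, Gilkey and Pohjanpelto [BGP] treated conformally flat metrics. Alexakis proved the general case in [A1] and the six papers [A2]; see also the 449-page monograph [A3]. His proof uses a "super divergence formula", the Fefferman–Graham ambient metric, and algebraic propositions whose proof occupies three papers.

Boulanger [B], for Weyl anomalies, and Boulanger, François and Lazzarini [BFL], for conformally invariant integrals, present the classification through BRST cohomology. They reduce to a small complex and compute explicitly the class that survives when the Weyl tensor is set to zero. Theorem 1 also requires that the remaining classes contain pointwise invariants. This is not a formal consequence of the descent equations (see Remark 11), and I know of no complete earlier proof of it other than Alexakis's.

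**What is new.** The contribution is the proof, and specifically two steps.

1. Proposition 3 shows that every $P$ as in Theorem 1 satisfies the Wess–Zumino consistency condition after adding an explicit divergence.
2. Proposition 7 shows that, apart from one class, the resulting cohomology is represented by pointwise invariants.

The first step adapts the continuation in the dimension used by Duff [D] for anomalies and by Branson [Br] for $Q$-curvature. The second uses infinitesimal characters, as Eastwood and Rice [ER] did for linear invariant operators. Sections 3 and 4 connect the two steps. They follow the descent method [BBH] and the variables of [B, BFL], with proofs included.

We use no result of Alexakis, no ambient metric, and no classification of local conformal invariants. Beyond standard linear and homological algebra, the inputs are Weyl's theorem on orthogonal invariants, the Chern–Gauss–Bonnet theorem, and three classical facts about enveloping algebras stated in Section 5.

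## 2. Making the linearization self-adjoint

Write $\delta_\phi$ for the derivative at $t=0$ along $e^{2t\phi}g$. For a natural scalar $Q$ of weight $n$, put
$$L_Q\phi=\delta_\phi Q+n\phi Q .$$
This is a linear differential operator that kills constants. We need a standard stability lemma (compare [G2]).

**Lemma 2.** *A linear combination of complete contractions of weight $n$ that vanishes in dimension $n$ vanishes in every dimension $n+k$, $k\ge 0$.*

*Proof.* For metrics $g_{ij}=\delta_{ij}+O(|x|^2)$ on $\mathbb R^{n+k}$, its value at $0$ is an $O(n+k)$-invariant polynomial in the independent variables $\partial^\alpha g_{ij}(0)$, $|\alpha|\ge2$. Each monomial contains $n$ derivatives and at most $n/2$ factors, hence at most $2n$ indices. By invariance under coordinate reflections, each index value occurs an even number of times. So at most $n$ values occur in a monomial.

If the polynomial is nonzero, invariance under permutations gives a monomial involving only $1,\dots,n$. The polynomial is then nonzero on the product of some $n$-dimensional metric with flat $\mathbb R^k$. This is impossible, since a flat factor does not change a complete contraction. ∎

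**Proposition 3.** *For $P$ as in Theorem 1, there is a natural scalar $Q$ of weight $n$ such that $Q-P$ is a divergence and $L_Q$ is formally self-adjoint in dimension $n$.*

*Proof.* Fix an expression for $P$ by complete contractions of the $\nabla^jR$, and use it in every dimension $n+k$. Its variation is computed from
$$\delta_\phi\Gamma^c_{ab}=\phi_a\delta^c_b+\phi_b\delta^c_a-\phi^cg_{ab},\qquad \delta_\phi R=2\phi R-g\wedge\nabla^2\phi,$$
where $\wedge$ is the Kulkarni–Nomizu product. Each resulting term contains at most one new factor of the metric. That factor either renames an index or contracts with itself to give $n+k$. Hence
$$L_P=L_0+kL_1,\tag{1}$$
where $L_0\phi$ and $L_1\phi$ are combinations of complete contractions with coefficients independent of $k$, and $\phi$ is differentiated in every term.

Integration by parts on a closed $(n+k)$-manifold gives
$$\delta_\phi\int P\,dV=\int\phi\,(L_0^*1+kQ)\,dV,\qquad Q:=P+L_1^*1 .$$
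Both $L_0^*1$ and $L_1^*1$ are divergences of weight $n$, given by formulas independent of $k$. By hypothesis $L_0^*1=0$ when $k=0$. By Lemma 2 the same holds for all $k$.

Write $L_Q=L_0'+kL_1'$ as in (1). The second variation
$$\delta_\psi\delta_\phi\int P\,dV=k\int\phi\,(kQ\psi+L_0'\psi+kL_1'\psi)\,dV$$
is symmetric in $\phi$ and $\psi$. Apply this to the product of $M^n$ with a flat $k$-torus, taking $\phi$ and $\psi$ to be functions on $M$. It follows that $L_0'+kL_1'$ is self-adjoint on $M$ for $k=1$ and $k=2$. Hence so is $L_0'$. ∎

For example, when $n=4$ and $P=|R|^2-2|\mathrm{Ric}|^2+\frac13\mathrm{Scal}^2$, we get $Q=P+\frac23\nabla^a\nabla_a\mathrm{Scal}$.

## 3. From a self-adjoint linearization to a cocycle

From now on the dimension is $n$. Indices refer to an orthonormal frame, which is rescaled along with the metric. Repeated indices are summed.

Let $\mathcal R=\bigoplus_w\mathcal R_w$ be the algebra generated by the components of the $\nabla^jR$, regarded as functions of a metric, a point and a frame. It is graded by weight, and the $\nabla_a$ act on it as derivations. Each $\mathcal R_w$ is a finite-dimensional $O(n)$-module, with $\mathcal R_0=\mathbb R$ and $\mathcal R_1=0$. By Weyl's theorem, natural tensors are exactly the $O(n)$-equivariant arrays of elements of $\mathcal R$.

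For a multi-index $\alpha$, let $\phi_\alpha$ denote the symmetrized covariant derivative of a function $\phi$. Form the algebra
$$\mathcal E=\mathcal R\otimes\Lambda[e^a,\ \omega_\alpha\ (|\alpha|\ge0)]$$
with anticommuting generators $e^a$ of weight $-1$ and $\omega_\alpha$ of weight $|\alpha|$. Here $e^a$ stands for the coframe and $\omega_\alpha$ for the linear map $\phi\mapsto\phi_\alpha$. We write $\omega$ for the generator with $|\alpha|=0$, and $\mathrm{vol}=e^1\cdots e^n$. An element with $p$ factors $e^a$ and $j$ factors $\omega_\alpha$ is thus a $p$-form that is an alternating multilinear differential expression in $j$ functions.

The algebra $\mathcal E$ has two odd derivations. One is $d=e^a\nabla_a$, with $de^a=0$. The other is the exterior derivative $s$ on the affine space of metrics $e^{2\phi}g$. It takes the conformal variation and writes $\omega$ in place of $\phi$. Thus $s^2=0$ and
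$$se^a=\omega e^a,\qquad s\omega=0,\qquad s\omega_a=-\omega\omega_a .$$

Let $\mathcal A=\bigoplus\mathcal A^{p,j}$ consist of the elements of weight zero on which $O(n)$ acts by the determinant. These are natural differential forms twisted by the orientation bundle. In particular:

- $\mathcal A^{n,0}$ consists of the forms $F\,\mathrm{vol}$ with $F$ a natural scalar of weight $n$;
- $d\mathcal A^{n-1,0}$ consists of those for which $F$ is a divergence.

On $\mathcal A^{p,j}$, the operator $d$ is the usual exterior derivative up to the sign $(-1)^j$. As this does not depend on the metric, $\mathbf d=d+s$ satisfies $\mathbf d^2=0$ on $\mathcal A$. We grade this complex by $p+j$.

For $\theta\in\mathcal A$ of degree $n+1$, evaluate its $(n,1)$-component on the function $1$ and write the result as $\tau(\theta)\,\mathrm{vol}$. Forms of weight zero are unchanged by constant rescalings of the metric, so
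$$\tau(\mathbf d\eta)\text{ is a divergence for every }\eta\in\mathcal A\text{ of degree }n.\tag{2}$$

**Lemma 4.** *If $L_Q$ is self-adjoint, there is a cocycle $\theta_Q\in\mathcal A$ of degree $n+1$ with $(n,1)$-component $\omega Q\,\mathrm{vol}$. In particular $\tau(\theta_Q)=Q$.*

*Proof.* We first show that $d$ is exact at $\mathcal A^{p,j}$ when $j\ge1$ and $p<n$. Filter by the total order $\sum|\alpha|$ of the factors $\omega_\alpha$. Commuting covariant derivatives only produces terms of lower order. So the part of $d$ that raises the order is the $\mathcal R$-linear derivation given by $d_0\omega_\alpha=e^a\omega_{\alpha a}$.

Identify products of $j$ factors $\omega_\alpha$ with alternating polynomials in $\xi_1,\dots,\xi_j\in\mathbb R^n$. Then $d_0$ is multiplication by $e^a(\xi_1+\dots+\xi_j)_a$. On the space of all polynomials this is the Koszul complex of $n$ independent linear forms, which is exact for $p<n$. Exactness survives tensoring with $\mathcal R$, fixing the weight, and averaging over permutations and $O(n)$. We can therefore lower the order of a closed element by subtracting an exact one, and repeat until nothing is left.

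Now put $\theta_1=\omega Q\,\mathrm{vol}$. Up to sign, $s\theta_1$ is the expression $(\phi L_Q\psi-\psi L_Q\phi)\,\mathrm{vol}$. By self-adjointness and integration by parts, $s\theta_1=-d\theta_2$ for some $\theta_2\in\mathcal A^{n-1,2}$. Then $ds\theta_2=s^2\theta_1=0$, so exactness gives $s\theta_2=-d\theta_3$, and so on. The process ends with $\theta_{n+1}\in\mathcal A^{0,n+1}$ and $s\theta_{n+1}=0$. Take $\theta_Q=\sum_j\theta_j$. ∎

## 4. A smaller complex

Let $\mathcal B\subset\mathcal R$ consist of the elements whose value at $x$ is unchanged under $g\mapsto e^{2\phi}g$ whenever $\phi(x)=0$ and $d\phi(x)=0$. It is a graded, $O(n)$-stable subalgebra. Let $I\subset\mathcal B$ be the ideal spanned by the elements of positive weight.

Write $\mathsf w$ for the operator that multiplies by the weight. An element $B\in\mathcal R$ lies in $\mathcal B$ exactly when its variation has the form
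$$\delta_\phi B=-\phi\,\mathsf wB+\phi_aK_aB .$$
This defines derivations $K_a:\mathcal B\to\mathcal R$ of weight $-1$.

Let $S_{ab}$ be the Schouten tensor, so that $\delta_\phi S_{ab}=-2\phi S_{ab}-\phi_{ab}$. Let $S_\alpha$, for $|\alpha|\ge2$, be the components of the totally symmetrized tensors $\nabla^{|\alpha|-2}S$. Put
$$D_a=\nabla_a+S_{ac}K_c .$$
Finally, let $J_{ac}$ be the infinitesimal rotations, acting on each tensor index by $J_{ac}v_i=\delta_{ai}v_c-\delta_{ci}v_a$.

**Lemma 5.**

(a) *$\mathcal R$ is the polynomial ring over $\mathcal B$ in the $S_\alpha$.*

(b) *The derivations $K_a$ and $D_a$ preserve $\mathcal B$, and*
$$[K_a,K_c]=0,\qquad [K_c,D_a]=J_{ac}-\delta_{ac}\mathsf w,\qquad [D_a,D_c]\in\sum I\,J_{ij}+\sum I\,K_i .\tag{3}$$

*Proof.* (a) We use the conformal normal scale (compare [FG]). If $\phi$ and $d\phi$ vanish at $x$, then at $x$ the metric $e^{2\phi}g$ has
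$$\widehat S_\alpha=S_\alpha-\phi_\alpha+\cdots .$$
The omitted terms form a polynomial over $\mathcal R$, without constant term, in the $\phi_\beta$ with $2\le|\beta|<|\alpha|$. Thus any finite set of the $S_\alpha$ can be given arbitrary values without changing the elements of $\mathcal B$. This proves algebraic independence.

The equations $\widehat S_\alpha=0$ have a unique recursive solution $(\phi_\alpha)$, and it lies in the ideal $(S)$ generated by the $S_\beta$. Evaluating $F\in\mathcal R$ in this scale gives an element $\pi F$, which lies in $\mathcal B$ by uniqueness. The map $\pi$ is a graded algebra projection onto $\mathcal B$ that kills $(S)$, and $F-\pi F\in(S)$. Induction on the weight shows that $\mathcal B$ and the $S_\alpha$ generate $\mathcal R$.

(b) Let $B\in\mathcal B_w$. If $\phi(x)=\psi(x)=0$, the identity $\delta_\phi\delta_\psi B=\delta_\psi\delta_\phi B$ reads
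$$\psi_a\,\delta_\phi(K_aB)=\phi_a\,\delta_\psi(K_aB)\quad\text{at }x .$$
Taking $d\phi(x)=0$ shows that $K_aB\in\mathcal B$. The general case then gives $[K_a,K_c]=0$.

The transformation law of the Levi-Civita connection is
$$\delta_\phi\nabla_aB=\nabla_a\delta_\phi B-\phi\nabla_aB+\phi_cJ_{ac}B .$$
When we add $\delta_\phi(S_{ac}K_cB)$, the second derivatives of $\phi$ cancel, leaving
$$\delta_\phi D_aB=-(w+1)\phi\,D_aB+\phi_c\,(D_aK_c+J_{ac}-w\delta_{ac})B .$$
So $D_aB\in\mathcal B$, and the second relation holds.

Modulo $(S)$ we have
$$[D_a,D_c]B\equiv[\nabla_a,\nabla_c]B+(\nabla_aS_{ci}-\nabla_cS_{ai})K_iB .$$
By the Ricci identity, $[\nabla_a,\nabla_c]$ is a constant multiple of $R_{acij}J_{ij}$. Applying $\pi$ gives the third relation. ∎

Put $f_a=\omega_a-S_{ab}e^b$ and $\Omega=e^af_a$. Direct substitution gives, for $B\in\mathcal B$,
$$\begin{aligned}
\mathbf de^a&=\omega e^a, &\qquad \mathbf df_a&=-\omega f_a-\nabla_cS_{ab}\,e^ce^b,\\
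\mathbf d\omega&=\Omega, & \mathbf dB&=e^aD_aB+f_aK_aB-\omega\,\mathsf wB .
\end{aligned}\tag{4}$$
The Cotton tensor $\nabla_cS_{ab}-\nabla_bS_{ac}$ has components in $I$, since its conformal variation involves only $\phi$ and $d\phi$. Hence
$$\mathcal C=\mathcal A\cap\big(\mathcal B\otimes\Lambda[e^a,f_a,\omega]\big)$$
is a subcomplex of $\mathcal A$.

**Lemma 6.** *The inclusion $\mathcal C\subset\mathcal A$ induces an isomorphism in cohomology.*

*Proof.* Filter both complexes by the number of factors $e^a$. This filtration is finite. In the associated graded complexes, $\mathbf d$ becomes $s$ and $f_a$ becomes $\omega_a$. Taking the part of weight zero and determinant type is an exact operation. So it suffices to show that
$$\mathcal E_0=\mathcal B\otimes\Lambda[e^a,\omega_a,\omega]\subset\mathcal E$$
induces an isomorphism in $s$-cohomology.

Now $sS_\alpha$ equals $-\omega_\alpha$ plus an $\mathcal R$-linear combination of the $\omega_\beta$ with $|\beta|<|\alpha|$. By Lemma 5(a), we therefore have a tensor product of complexes
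$$\mathcal E=\mathcal E_0\otimes\big(\mathbb R[S_\alpha]\otimes\Lambda[sS_\alpha]\big).$$
The second factor is a polynomial de Rham complex, whose cohomology is $\mathbb R$ in degree zero. ∎

Let $\mathcal V\subset\mathcal C$ consist of the multiples of $\omega\,\mathrm{vol}$. It is a subcomplex, since $\mathbf d(\omega\,\mathrm{vol})=0$. Its elements of degree $n+1$ are the forms $\omega W\,\mathrm{vol}$ with $W\in\mathcal B_n$ a natural scalar. By (4), such a form is closed exactly when $K_aW=0$ for all $a$, that is, when $W$ is a local conformal invariant.

## 5. The cohomology computation

**Proposition 7.** $\dim H^{n+1}(\mathcal C/\mathcal V)\le1$.

We complexify all spaces in this section. The symbols $\Lambda^r$ and $\mathrm{Sym}^j$ denote exterior and symmetric powers of the standard $O(n)$-module.

### Step 1. Passing to Lie algebra cohomology

The derivations $D_a,K_a,J_{ac},\mathsf w$ map $\mathcal B$ into $I$. For $K_a$ this holds because $\mathcal B_1=0$. They therefore preserve every power of $I$, and act on
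$$N=I^m/I^{m+1},\qquad m\ge0 .$$
By (3), the $D_a$ commute on $N$. The $D_a$ and $K_a$ transform as vectors and have weights $1$ and $-1$. Together with (3), these are the commutation relations of the conformal algebra $\mathfrak g=\mathfrak{so}(n+2,\mathbb C)$. Thus $N$ is a $\mathfrak g$-module with a compatible $O(n)$-action and finite-dimensional weight spaces $N_w$. Put
$$\mathfrak k=\operatorname{span}(J_{ac}),\qquad\mathfrak l=\mathfrak k\oplus\mathbb C\mathsf w,\qquad\mathfrak u=\operatorname{span}(K_a).$$
Then $\mathfrak l\oplus\mathfrak u$ is a parabolic subalgebra.

Filter $\mathcal C$ and $\mathcal V$ by requiring the coefficients to lie in $I^m$. The filtration is finite, because the coefficients have weight at most $n$. Denote the graded pieces by $\mathcal C(N)$ and $\mathcal V(N)$. Their differential is (4) with the Cotton term omitted. This is the Chevalley–Eilenberg differential, with $e^a,f_a,\omega$ dual to $D_a,K_a,-\mathsf w$. More precisely:

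- $\mathcal C(N)$ is the direct summand of the relative complex $C^*(\mathfrak g,\mathfrak k;N)$ of weight zero and determinant type.
- $\mathcal V(N)$ is $\omega\,\mathrm{vol}$ times the $O(n)$-invariant part of weight $n$ in $C^*(\mathfrak u;N)=N\otimes\Lambda[f_a]$, whose differential is $f_aK_a$.

It suffices to show that $H^{n+1}(\mathcal C(N)/\mathcal V(N))$ has dimension at most one for $m=0$ and vanishes for $m\ge1$.

### Step 2. Only the trivial infinitesimal character contributes

Let $Z$ be the centre of the enveloping algebra $U(\mathfrak g)$. Choose positive roots that include those of $\mathfrak u$. Write weights of $\mathfrak g$ as $(\mu_0,\dots,\mu_l)$, where $\mu_0$ is the eigenvalue of $-\mathsf w$ and the other entries form a weight of $\mathfrak k$. The half sum of the positive roots is $\rho=(l,l-1,\dots,0)$. Since its last entry is zero, its Weyl orbit consists of all its signed permutations.

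We use three classical theorems.

- **Harish-Chandra** [H, §23]. The centre $Z$ acts on a highest weight vector of weight $\mu$ by a character $\chi_\mu$. One has $\chi_\mu=\chi_0$ if and only if $\mu+\rho$ lies in the Weyl orbit of $\rho$.
- **Wigner's lemma** [BW, §I.4]. The action of $Z$ on $N$ induces on $H^*(\mathfrak g,\mathfrak k;N)=\operatorname{Ext}^*_{\mathfrak g,\mathfrak k}(\mathbb C,N)$ the scalar action by $\chi_0$.
- **Casselman–Osborne** [CO]. For $z\in Z$, let $z_{\mathfrak l}$ be the element of the centre of $U(\mathfrak l)$ with $z-z_{\mathfrak l}\in U(\mathfrak g)\mathfrak u$. Then $z$ and $z_{\mathfrak l}$ act identically on $H^*(\mathfrak u;N)$.

By Wigner's lemma, $Z$ acts on the cohomology of $\mathcal C(N)$ by $\chi_0$. By Casselman–Osborne, it acts on the cohomology of $\mathcal V(N)$ by $\chi_\mu$ with $\mu=(-n,0,\dots,0)$. This character is also $\chi_0$, since $\mu+\rho=(-l,l-1,\dots,0)$.

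The centre preserves each $N_w$, so $N$ is the direct sum of its generalized eigenspaces for $Z$. Write $N=N^\circ\oplus N'$, where $N^\circ$ belongs to $\chi_0$ and $N'$ is the sum of the others. Both summands are stable under $\mathfrak g$. They are also stable under $O(n)$, because automorphisms of $\mathfrak g$ fix $\chi_0$.

It follows that $\mathcal C(N')$ and $\mathcal V(N')$ are acyclic, and hence so is their quotient. We may therefore replace $N$ by $N^\circ$.

### Step 3. A normal form

Write a cochain of degree $n+1$ as $\omega\beta+\gamma$, with $\beta$ and $\gamma$ free of $\omega$. The terms containing $\omega$ in (4) add up to $-\omega$ times the total weight, which is zero. So $\mathbf d\beta$ and $\mathbf d\gamma$ are also free of $\omega$, and
$$\mathbf d(\omega\beta+\gamma)=(\Omega\beta+\mathbf d\gamma)-\omega\,\mathbf d\beta .\tag{5}$$

The form $\Omega$ is symplectic in the $2n$ variables $e^a,f_a$. By the linear Lefschetz theorem, multiplication by $\Omega^i$ is an isomorphism from degree $n-i$ to degree $n+i$ in $\Lambda[e^a,f_a]$. Hence $\gamma=\Omega\eta$ for a unique cochain $\eta$ free of $\omega$, and subtracting $\mathbf d(\omega\eta)$ removes $\gamma$. (The same reduction underlies Rumin's complex [R].)

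Every element of $\mathcal V(N^\circ)$ is divisible by $\omega$. By (5), every class in $H^{n+1}(\mathcal C(N^\circ)/\mathcal V(N^\circ))$ therefore has a representative
$$\omega\beta\quad\text{with}\quad\Omega\beta=0 .$$

Write $\beta=\sum_q\beta_q$, where $\beta_q$ has $q$ factors $f_a$ and $n-q$ factors $e^a$. Its coefficients have weight $n-2q$, so $q\le l$. Each $\beta_q$ is killed by $\Omega$.

Apply the Hodge star to the factors $e^a$. This removes the determinant twist and turns multiplication by $\Omega$, up to sign, into the map
$$\sum_a\iota_a\otimes\varepsilon_a:\ \Lambda^q\otimes\Lambda^q\longrightarrow\Lambda^{q-1}\otimes\Lambda^{q+1},\tag{6}$$
where $\iota_a$ and $\varepsilon_a$ are interior and exterior multiplication. Let $Y_q$ be its kernel. Then
$$\beta_q\in(N^\circ_{n-2q}\otimes Y_q)^{O(n)} .\tag{7}$$

If $m=0$, then $N=\mathbb C$ and only $q=l$ occurs. Since $\Lambda^l$ is irreducible under $O(n)$, the space (7) has dimension at most one. This settles the case $m=0$.

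For $m\ge1$, note that $\omega\beta_0\in\mathcal V(N^\circ)$. It remains to show that (7) vanishes for $q\ge1$.

### Step 4. The remaining components vanish

**Lemma 8.** *Let $1\le q\le l$. If $\Lambda^r$ occurs in the $O(n)$-module $\mathrm{Sym}^j\otimes Y_q$, then $r\le2$. If moreover $j=0$, then $r=0$.*

*Proof.* The map (6) is $GL(n)$-equivariant, and it is onto by the Lefschetz theorem with $i=2$. By Pieri's rule its source has exactly one more irreducible constituent than its target. So $Y_q$ is irreducible under $GL(n)$. It contains $\eta\otimes\eta$ for every real decomposable $q$-vector $\eta$, and is therefore spanned by these tensors.

Thus $\mathrm{Sym}^j\otimes Y_q$ is spanned by the tensors $\xi^j\otimes\eta\otimes\eta$ with $\xi\in\mathbb R^n$. Choose an orthonormal basis adapted to the $q$-plane of $\eta$ and its orthogonal complement, such that $\xi$ has at most two nonzero coordinates. Reflection in any other coordinate fixes $\xi^j\otimes\eta\otimes\eta$. Its image under an equivariant map to $\Lambda^r$ therefore involves at most two coordinates, and vanishes if $r>2$.

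If $j=0$, all coordinate reflections fix the tensor, so its image vanishes if $r>0$. ∎

The space $Y_2$ is the space of algebraic curvature tensors, so $\mathcal R_2\cong Y_2$. By Lemma 8, $\Lambda^2$ does not occur in $\mathcal R_2$.

**Lemma 9.** *If $m\ge1$ and $1\le q\le l$, then $(N^\circ_{n-2q}\otimes Y_q)^{O(n)}=0$.*

*Proof.* Since $Y_q$ is self-dual under $O(n)$, a nonzero invariant gives a nonzero equivariant map $t:Y_q\to N^\circ_{n-2q}$. The $K_a$ commute and lower the weight. Take the largest $j\ge0$ for which some $K_{a_1}\cdots K_{a_j}t$ is nonzero. We obtain a nonzero equivariant map
$$\mathrm{Sym}^j\otimes Y_q\longrightarrow N^\circ_p,\qquad p=n-2q-j,$$
whose image is killed by $\mathfrak u$. Since $m\ge1$, we have $p\ge2$.

Let $E$ be an irreducible $O(n)$-submodule of the image. A highest weight vector for $\mathfrak k$ in $E$, of weight $\lambda$, is a highest weight vector for $\mathfrak g$ of weight $(-p,\lambda)$. It lies in $N^\circ$, so by Harish-Chandra's theorem
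$$(l-p,\ \lambda_1+l-1,\ \lambda_2+l-2,\ \dots,\ \lambda_l)$$
is a signed permutation of $(l,\dots,1,0)$.

The first entry has absolute value $l-i$, where $i=\min(p,n-p)$. Since $\lambda$ is dominant, the other entries decrease strictly in absolute value, and only the last can be negative. Hence $\lambda$ consists of $i$ ones followed by zeros, up to the sign of its last entry. Consequently $E$ is $\Lambda^i$ or $\Lambda^i\otimes\det$. In other words,
$$E\cong\Lambda^r\quad\text{with}\quad r=p\ \text{ or }\ r=n-p=2q+j .$$

In both cases $r\ge2$. Lemma 8 forces $r=2$ and $j\ge1$. Then $2q+j\ge3$, so we must have $p=r=2$. But then $\Lambda^2$ occurs in $N_2$, which is a subquotient of $\mathcal R_2$. This is a contradiction. ∎

This completes the proof of Proposition 7.

## 6. Proof of Theorem 1

Let $X$ be the space of natural scalars of weight $n$, modulo divergences and local conformal invariants. By (2) and Lemma 6, $\tau$ induces a linear map
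$$H^{n+1}(\mathcal C)\cong H^{n+1}(\mathcal A)\longrightarrow X .$$
It kills the image of $H^{n+1}(\mathcal V)$, because the cocycles there are the forms $\omega W\,\mathrm{vol}$ with $W$ a local conformal invariant. The exact sequence
$$H^{n+1}(\mathcal V)\to H^{n+1}(\mathcal C)\to H^{n+1}(\mathcal C/\mathcal V)$$
and Proposition 7 show that its image in $X$ has dimension at most one.

By Proposition 3 and Lemma 4, this image contains the class of every $P$ with conformally invariant integral. By the Chern–Gauss–Bonnet theorem, $\operatorname{Pf}$ is such a scalar, and its integral over the round sphere is nonzero. Divergences integrate to zero, and local conformal invariants vanish on the sphere because it is locally conformally flat. So the class of $\operatorname{Pf}$ in $X$ is nonzero and spans the image.

Hence $P-c\operatorname{Pf}$ is zero in $X$ for some constant $c$, which is the theorem. ∎

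**Remark 10 (Weyl anomalies).** The argument also proves the following classification (compare [B]). If $Q$ is a natural scalar of weight $n$ and $L_Q$ is self-adjoint, then
$$Q=W+c\operatorname{Pf}+L_F^*1$$
for a local conformal invariant $W$, a constant $c$ and a natural scalar $F$ of weight $n$. The last term is the conformal gradient of $\int F\,dV$.

Indeed, $L_{\operatorname{Pf}}\phi$ is the contraction of $\nabla^2\phi$ with a divergence-free Lovelock tensor, so $L_{\operatorname{Pf}}$ is self-adjoint. The proof above then gives $\theta_Q=c\,\theta_{\operatorname{Pf}}+\omega W\,\mathrm{vol}+\mathbf d\eta$. Let $F\,\mathrm{vol}$ be the $(n,0)$-component of $\eta$, and integrate the $(n,1)$-component of this identity.

**Remark 11 (why Proposition 3 is needed).** Descent alone cannot give Theorem 1. Adjoin to the metric a conformally invariant twisted $(n-2)$-form $\sigma$ and a density $\nu$ transforming by
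$$\nu\mapsto\nu+d\phi\wedge d\sigma .$$
Then $\int\nu$ is conformally invariant. The only natural twisted $(n-1)$-forms of weight zero that are linear in $(\sigma,\nu)$ are the multiples of $d\sigma$, and these are closed. So no divergence makes $\nu$ pointwise invariant. In this example the linearization is skew-adjoint, and Proposition 3 is what rules out such an obstruction for curvature invariants.
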